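\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{The Hurwitz--Radon theorem in large codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hurwitz and Radon found all the types $[r,s,n]$ of real orthogonal
multiplications of codimension $n-s=0$. Lam and Yiu did the same for
$n-s\leq 5$.

In this paper, we prove that up to codimension $r-(2+o(1))\log_2 r$ the only
types are those obtained by restricting the examples of Hurwitz and Radon.
The constant $2$ cannot be lowered. This solves the Hurwitz problem, and
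determines the range dimensions of full orthogonal multiplications, in all
these codimensions.

We also prove a gap theorem. If $r\leq s$ and $n\leq r+s-2\log_2 r-2$, then
the range dimension $n$ of a full orthogonal multiplication is the
Hopf--Stiefel number $r\circ s$. For $r\leq 11$ it is enough that
$n\leq r+s-3$. In particular, the octonion multiplication is the only one of
type $[8,8,n]$ with $n\leq 13$, which is false for $n=14$.
\end{abstract}

\maketitle

\section{Introduction}
An orthogonal multiplication of type $[r,s,n]$ is a bilinear map
$F:\R^r\times\R^s\rightarrow\R^n$ such that $|F(x,y)|=|x||y|$. Equivalently,
it is an identity
$$
(x_1^2+\cdots+x_r^2)(y_1^2+\cdots+y_s^2)=z_1^2+\cdots+z_n^2
$$
in which the $z_i$ are real bilinear forms. We call $d:=n-s$ its codimension,
and we say $F$ is {\em full} if its image spans $\R^n$. The Hurwitz problem
asks for the least $n$, denoted by $r*s$, for which such an $F$ exists. Its
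history is told in Shapiro's book~\cite{Sh}. The answer is now known to depend
on the ground field~\cite{ZZ}, and we work over $\R$ throughout.

Hurwitz and Radon showed that the type $[r,n,n]$ occurs exactly when $n$ is
divisible by $\delta(r)$, the dimension of an irreducible module of the
Clifford algebra $C_{r-1}$. We shall call a type $[r,s,n]$ {\em classical} if
the interval $[s,n]$ contains a multiple of $\delta(r)$. Every classical type
occurs, since we may shrink the second factor and enlarge the range of a
square multiplication. One would like to know how far the theorem of Hurwitz
and Radon reaches, that is, to estimate
$$
t(d):=\sup\{r:\text{some nonclassical type }[r,s,s+d]\text{ occurs}\}.
$$

The question has been approached one codimension at a time. Adem~\cite{A}
classified the multiplications with $d=1$, and Gauchman and Toth~\cite{GT}
those with $d=2$. After the work of Berger and Friedland~\cite{BF}, Lam and
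Yiu~\cite{LY1} determined the types with $d\leq 5$. At $d=6$ one meets Lam's
multiplication of type $[10,10,16]$, which is not a restriction of any square
one~\cite{Z}. For general $d$ there are the $K$-theoretic conditions
(see~\cite{DI} and~\cite[Chapter 12]{Sh}), but they control the power of $2$
in $n$ only up to a factor exponential in $d$.

In this paper we find the growth of $t(d)$ to second order. Set
\begin{equation}\label{lambda}
\lambda(d):=\max\{j:\delta(j)\leq 8j(j-1)d\},
\end{equation}
which is at most $2\log_2 d+O(\log\log d)$. We prove that
$t(d)\leq d+\lambda(d)$ for all $d\geq 1$. Together with well-known examples,
this gives
\begin{equation}\label{limit}
t(d)=d+O(\log d),\qquad
\limsup_{d\rightarrow\infty}\frac{t(d)-d}{\log_2 d}=2.
\end{equation}
It follows that if $\overline{s}$ is the least multiple of $\delta(r)$ with
$\overline{s}\geq s$, then
$$
\min\{\overline{s},\,r+s-\lambda(r)\}\leq r*s\leq\overline{s}
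$$
for all $r$ and $s$.

A finer question is which $n$ are the range dimensions of full
multiplications. It is of geometric interest because, for $r=s$, the Hopf map
$(2F(x,y),|x|^2-|y|^2)$ is a harmonic map from $S^{2r-1}$ to $S^n$. It was
studied by Parker~\cite{P} for $(r,s)=(3,3)$, by Chi and Wang~\cite{CW} for
$(3,4)$, and by Toth~\cite{T} for $(4,4)$. In each case a gap follows the
smallest range dimension. We show that this is a general phenomenon. Let
$2\leq r\leq s$ and set
\begin{equation}\label{kappa}
\kappa(r):=\max\{j:j+\delta(j)\leq r\},
\end{equation}
which is less than $2\log_2 r+2$. We prove that a full multiplication with
$n\leq r+s-\kappa(r)$ is surjective, and that $n$ is then the Hopf--Stiefel
number $r\circ s$. When $r\leq 11$, the same holds for $n\leq r+s-3$.

In Section 2, we fix notation and collect the examples that limit what can be
proved.

Section 3 recalls the description, due to Lam and Yiu, of the fibers of $F$
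and of the multiplication hidden behind each fiber. A generic fiber is a sphere
$S^{k-1}$ with $k\geq r-d$.

In Section 4 we view the image of $F$ as a submanifold near a generic point.
Its tangent space is a module of $C_{k-1}$. The key observation is that all
its shape operators commute with the Clifford action and have small rank. When
$k$ is large, they must vanish, so that a full $F$ is surjective and
$\delta(k)$ divides $n$.

Section 5 supplies what is needed to pass from $\delta(k)$ to $\delta(r)$. We
complete the Hurwitz matrices of $F$ to complex structures that nearly
anticommute, and deduce that $n$ lies within $8j(j-1)d$ of a multiple of
$\delta(j+1)$ for each $j<r$.

In Section 6 we put these together. The first two theorems follow at once. For
$r\leq 11$ one more case must be excluded, in which the image is a
hypersurface. We show that it would be a quadric, and that this would lift a
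map $S^7\rightarrow S^4$ of Hopf invariant one to $SO(5)$.

\section{Clifford modules and orthogonal multiplications}
Let $C_p$ be the real algebra generated by $e_1,\cdots,e_p$ with $e_i^2=-1$
and $e_ie_l=-e_le_i$ for $i\neq l$. The dimension of any $C_{j-1}$-module is a
multiple of $\delta(j)$, where
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}
\hline
$j$&1&2&3&4&5&6&7&8\\
\hline
$\delta(j)$&1&2&4&4&8&8&8&8\\
\hline
\end{tabular}
\end{center}
and $\delta(j+8)=16\delta(j)$. The Hurwitz--Radon theorem says that the type
$[j,m,m]$ occurs if and only if $\delta(j)$ divides $m$~\cite{H},~\cite{Sh}.
We read off from the table that
\begin{equation}\label{delta}
\delta(j+1)\in\{\delta(j),2\delta(j)\},\quad
\delta(j)\geq\max\{j,2^{j/2-1}\},\quad \delta(2a)\mid 2^a.
\end{equation}
Hence $\kappa(r)<2\log_2 r+2$. Likewise $\lambda$ is nondecreasing,
$\lambda(d)\geq 2$, and
$$
\lambda(d)\leq 2\log_2 d+4\log_2\lambda(d)+8,
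$$
which gives the estimate stated after~\eqref{lambda}.

From now on, $F:X\times Y\rightarrow Z$ is an orthogonal multiplication of type
$[r,s,n]$, and we write $xy$ for $F(x,y)$. Polarization gives
\begin{equation}\label{polar}
\la xy,x'y'\ra+\la xy',x'y\ra=2\la x,x'\ra\la y,y'\ra.
\end{equation}
For $w\in Z$ define $M_w:X\rightarrow Y$ by
$$
\la M_wx,y\ra=\la w,xy\ra.
$$
The operator norm of $M_w$ is at most $|w|$. The multiplication is full exactly
when $M_w\neq 0$ for all $w\neq 0$.

$F$ induces a map
\begin{equation}\label{proj}
\widehat{F}:\R P^{r-1}\times\R P^{s-1}\rightarrow\R P^{n-1}.
\end{equation}
In mod $2$ cohomology it pulls the generator back to $a+b$ in the ring
${\mathbb F}_2[a,b]/(a^r,b^s)$. The Hopf--Stiefel number $r\circ s$ is the
least $m$ with $(a+b)^m=0$ in this ring. Thus $n\geq r\circ s$.

Two multiplications of types $[r,s,n]$ and $[r,s',n']$ have a direct sum of
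type $[r,s+s',n+n']$. The following examples are standard.

\begin{example}\label{ex1}
Let $a\geq 4$. By~\eqref{delta} the type $[2a,2^a,2^a]$ occurs. Interchanging
the factors, we obtain the type $[2^a,2a,2^a]$, with $r=2^a$ and $d=2^a-2a$.
It is not classical because $\delta(2^a)>2^a$. Hence
$$
t(d)\geq d+2a>d+2\log_2 d
$$
for these $d$. Similarly, the type $[d+1,1,d+1]$ shows that $t(d)\geq d+1$ for
all $d\geq 8$. In both cases we can make $s$ as large as we please by adding a
square multiplication.
\end{example}

\begin{example}\label{ex2}
Let $r\geq 2$ and $\delta(r)\mid s$. A multiplication of type $[r,s,s]$ remains
full when $Y$ is replaced by a hyperplane $y_0^\perp$, since the hyperplanes
$(xy_0)^\perp$ of $Z$ vary with $x$. Adding the one of type $[r,1,r]$, we obtain
a full multiplication of type $[r,s,r+s]$.
\end{example}

\begin{example}\label{ex3}
Lagrange's identity
$$
|x|^2|y|^2=\Big|\sum_i x_i\overline{y}_i\Big|^2+\sum_{i<l}|x_iy_l-x_ly_i|^2
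$$
gives a full multiplication of type $[4,4,7]$ on $\R^4$, and a full one of type
$[8,8,14]$ on ${\mathbb C}^4$.
\end{example}

\section{The hidden multiplication of Lam and Yiu}
The material in this section goes back to Lam~\cite{L}, Yiu~\cite{Y} and their
joint work~\cite{LY2}; see also~\cite[Chapter 15]{Sh}. We include the proof
because we need the formulae.

Let $u$ be a unit vector in the image of $F$, so that $M_u$ has norm $1$. Set
$$
X_u:=\{x\in X:|M_ux|=|x|\},\qquad Y_u:=M_uX_u.
$$
Then $X_u$ is the eigenspace of $M_u^{t}M_u$ for its largest eigenvalue $1$.
Therefore $M_u$ maps $X_u^\perp$ into $Y_u^\perp$ with norm less than $1$. For
$x\in X_u$ we write $\overline{x}:=M_ux$. On
$$
V_u:=X_u^\perp\oplus Y
$$
we use the positive definite quadratic form
\begin{equation}\label{norm}
\|(p,q)\|^2:=|p|^2+|q|^2-2\la M_up,q\ra.
\end{equation}
Lastly, for $x\in X_u$ define $L_x:V_u\rightarrow Z$ by
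$$
L_x(p,q):=p\overline{x}+xq.
$$

\begin{lemma}\label{hidden} We have
\begin{description}
\item[(1)] Two unit vectors $x,y$ satisfy $xy=u$ if and only if $x\in X_u$ and
$y=\overline{x}$.
\item[(2)] $L_xm$ is bilinear in $x\in X_u$ and $m\in V_u$, and
$|L_xm|=|x|\,\|m\|$.
\item[(3)] For a unit $x\in X_u$, the image of $dF$ at $(x,\overline{x})$ is
$L_xV_u$. In particular, the rank of $dF$ there is $r+s-\dim X_u$.
\end{description}
\end{lemma}

\begin{proof} For unit vectors, $xy=u$ means $\la M_ux,y\ra=1$. This gives the
first statement, so that $x\overline{x}=|x|^2u$ on $X_u$. Since $p\perp x$, it
follows from~\eqref{polar} that
$$
\la p\overline{x},xq\ra=-\la pq,x\overline{x}\ra=-|x|^2\la M_up,q\ra,
$$
which gives the second.

The image of $dF$ at $(x,\overline{x})$ is $X\overline{x}+xY$. For $x'\in X_u$,
polarizing $x\overline{x}=|x|^2u$ yields
$$
x'\overline{x}=2\la x,x'\ra u-x\overline{x'}\in xY.
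$$
So the image is $X_u^\perp\overline{x}+xY=L_xV_u$.
\end{proof}

\begin{definition} Let $k$ be the minimum of $\dim X_u$ over the unit vectors
$u$ in the image of $F$. We call $u$ {\em regular} if $\dim X_u=k$, and we set
$$
N:=r+s-k.
$$
\end{definition}

By Lemma~\ref{hidden}, $N$ is the maximal rank of $dF$. It is attained on an
open dense subset of $X\times Y$. Since $N\leq n$, we have
\begin{equation}\label{k}
k\geq r+s-n=r-d.
\end{equation}

\section{The second fundamental form of the image}
Fix a regular $u$ and a unit $x_0\in X_u$. By the constant rank theorem, $F$
maps a neighborhood $\Omega$ of $(x_0,\overline{x}_0)$ in $X\times Y$
submersively onto an $N$-dimensional submanifold $\Sigma$ of $Z$. Let $T$ be
the tangent space to $\Sigma$ at $u$. For $\xi\perp T$ consider the quadratic
form
$$
b_\xi(p,q):=2\la M_\xi p,q\ra
$$
on $V_u$. Its eigenvalues are taken with respect to~\eqref{norm}.

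The first statement below belongs to the theory of Lam and Yiu. The argument
for the third is in the spirit of Ferus's work on relative nullity~\cite{F} and
of the Clifford structure that Landsberg found on varieties with degenerate
secants~\cite{La}.

\begin{proposition}\label{shape} We have
\begin{description}
\item[(1)] $L_xV_u=T$ for every nonzero $x\in X_u$. Hence $\delta(k)$ divides
$N$.
\item[(2)] For $\xi\perp T$, the map $M_\xi$ vanishes on $X_u$ and takes values
in $Y_u^\perp$. The form $b_\xi$ has ${\rm rank}\,M_\xi$ positive eigenvalues
and as many negative ones.
\item[(3)] For $\xi\perp T$, the multiplicity of every eigenvalue of $b_\xi$ is
divisible by $\delta(k)$. Hence $\delta(k)$ divides ${\rm rank}\,M_\xi$.
\end{description}
\end{proposition}

\begin{proof} For a unit $x\in X_u$ near $x_0$, the point $(x,\overline{x})$
lies in $\Omega$ and is mapped to $u$. So $L_xV_u=T$ by Lemma~\ref{hidden}.
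Since $L_x$ is linear in $x$, we have $L_xV_u\subset T$ for all $x\in X_u$.
Thus $L$ is an orthogonal multiplication of type $[k,N,N]$, and the first
statement follows.

For a unit $x\in X_u$, both $xY$ and $X\overline{x}$ lie in $T$. This says that
$M_\xi x=0$ and $M_\xi^{t}\overline{x}=0$. In particular, $M_\xi$ keeps its rank
when restricted to $X_u^\perp$, and $b_\xi$ is the sum of that many hyperbolic
planes and a zero form. This is the second statement.

Let $S_\xi$ be the shape operator of $\Sigma$ at $u$. For a unit $x\in X_u$ near
$x_0$ and for $m=(p,q)\in V_u$, the curve
\begin{equation}\label{curve}
\gamma(\tau):=(x+\tau p)(\overline{x}+\tau q)=u+\tau L_xm+\tau^2pq
\end{equation}
lies in $\Sigma$ for small $\tau$. Therefore
$\la S_\xi L_xm,L_xm\ra=\la\gamma''(0),\xi\ra=b_\xi(m)$. The right hand side
does not depend on $x$. So the polynomial identity
$$
\la S_\xi L_xm,L_xm\ra=|x|^2b_\xi(m)
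$$
holds for $x$ in an open subset of $X_u$, and hence for all $x\in X_u$.

It follows that for each unit $x\in X_u$, the isometry $L_x:V_u\rightarrow T$
carries every eigenspace of $b_\xi$ onto the eigenspace of $S_\xi$ with the same
eigenvalue. If $\mu$ is the dimension of such an eigenspace, then $L$ restricts
to an orthogonal multiplication of type $[k,\mu,\mu]$. So $\delta(k)$ divides
$\mu$.
\end{proof}

\begin{corollary}\label{thin} If $F$ is full and $n>N$, then
$\delta(k)\leq r-k$.
\end{corollary}

\begin{proof} Take a nonzero $\xi\perp T$. Then $M_\xi\neq 0$ by fullness. Its
rank is a multiple of $\delta(k)$, and is at most $\dim X_u^\perp=r-k$.
\end{proof}

When $n=N$, a single fiber already detects the Hopf--Stiefel number.

\begin{proposition}\label{onto} If $n=N$, then $n=r\circ s$ and $F$ is
surjective.
\end{proposition}

\begin{proof} Let $u$ be regular. By Lemma~\ref{hidden}, $[u]$ is a regular
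value of the map $\widehat{F}$ in~\eqref{proj}, and its preimage is
$$
\{([x],[\overline{x}]):0\neq x\in X_u\}.
$$
This submanifold is Poincar\'{e} dual to $(a+b)^{n-1}$. It projects
diffeomorphically onto a linear $\R P^{k-1}$ in $\R P^{r-1}$, so that $a^{k-1}$
is nonzero on it. Hence $(a+b)^{n-1}\neq 0$, whereas $(a+b)^n=0$. That is,
$n=r\circ s$.

If $\widehat{F}$ missed a point, it could be deformed into $\R P^{n-2}$, which
would give $(a+b)^{n-1}=0$. So $\widehat{F}$, and with it $F$, is surjective.
\end{proof}

\section{Almost anticommuting complex structures}
In this section $\|A\|^2:={\rm tr}(A^{t}A)$ for a matrix $A$.

\begin{lemma}\label{complete} Suppose $n$ is even. Then there are orthogonal
complex structures $J_1,\cdots,J_{r-1}$ on $Z$ such that
$$
\|J_iJ_l+J_lJ_i\|^2\leq 8d,\qquad i\neq l.
$$
\end{lemma}

\begin{proof} Let $x_0,\cdots,x_{r-1}$ be an orthonormal basis of $X$. Identify
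$Y$ with $x_0Y\subset Z$, and set $A_iy:=x_iy$ for $i\geq 1$.
By~\eqref{polar} we have $\la y,A_iy'\ra=-\la A_iy,y'\ra$, so that
$|y+A_iy'|=|A_iy-y'|$. Therefore
$$
J_i(y+A_iy'):=A_iy-y'
$$
is a well-defined isometry of $Y+A_iY$ whose square is $-Id$. This space has
even dimension, and so does its orthogonal complement in $Z$. We extend $J_i$ by
any orthogonal complex structure on the complement.

For $i\neq l$, the operator $K:=J_iJ_l+J_lJ_i$ is symmetric, of operator norm at
most $2$. For $y,y'\in Y$,~\eqref{polar} gives
$$
\la Ky,y'\ra=-\la A_ly,A_iy'\ra-\la A_iy,A_ly'\ra=0.
$$
So if $\Pi$ is the orthogonal projection onto the $d$-dimensional space
$Y^\perp$, then $\|K\|^2\leq 2\|K\Pi\|^2\leq 8d$.
\end{proof}

The next lemma uses the averaging method of Gowers and Hatami~\cite{GH} for
approximate representations of finite groups. Approximate Clifford relations
were used earlier for dimension estimates by Slofstra~\cite{Sl}. The
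inequality~\eqref{union} in the proof is a form of the quantum union
bound~\cite{G}.

\begin{lemma}\label{stable} Let $J_1,\cdots,J_p$ be orthogonal complex
structures on $\R^n$ with $\|J_iJ_l+J_lJ_i\|^2\leq\epsilon$ for $i\neq l$. Then
there is a multiple $m$ of $\delta(p+1)$ such that
$$
|n-m|\leq p(p-1)\epsilon.
$$
\end{lemma}

\begin{proof} For $I\subset\{1,\cdots,p\}$, let $e_I\in C_p$ and $J_I$ be the
products taken in increasing order. Let $G$ be the group of the elements
$\pm e_I$, and set $f(\pm e_I):=\pm J_I$. We write $\E$ for the average over
$G$. We first show that
\begin{equation}\label{step}
\E_g\|f(e_ig)-J_if(g)\|^2\leq(i-1)\epsilon.
\end{equation}

The map $R_l(A):=-J_lAJ_l^{-1}$ is an orthogonal involution of the space of
matrices, so that $P_l:=(Id+R_l)/2$ is an orthogonal projection. Put $v:=J_i$.
By hypothesis $\|(Id-P_l)v\|^2\leq\epsilon/4$ for $l<i$. If $g=\pm e_I$ and
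$l_1<\cdots<l_c$ are the elements of $I$ less than $i$, then
$$
\|f(e_ig)-J_if(g)\|=\|R_{l_1}\cdots R_{l_c}v-v\|.
$$
Hence the left hand side of~\eqref{step} is $2D$, where
$$
D:=\la v,v-P_1\cdots P_{i-1}v\ra.
$$
Set $v_i:=v$ and $v_l:=P_lv_{l+1}$ for $l<i$. Then
$$
D=\sum_{l<i}\la(Id-P_l)v,(Id-P_l)v_{l+1}\ra,
$$
while
$$
\sum_{l<i}\|(Id-P_l)v_{l+1}\|^2=\|v\|^2-\|v_1\|^2=2D-\|v-v_1\|^2\leq 2D.
$$
The Cauchy--Schwarz inequality now gives
\begin{equation}\label{union}
D\leq 2\sum_{l<i}\|(Id-P_l)v\|^2\leq(i-1)\epsilon/2,
\end{equation}
which proves~\eqref{step}.

Next, for $h\in G$ set $\phi_h(g):=f(g)^{t}f(gh)$. This is a function on the
cube $G/\{\pm 1\}\simeq{\mathbb F}_2^p$ with values in the orthogonal matrices.
Since $\phi_h(g)=(J_if(g))^{t}(J_if(gh))$, two applications of~\eqref{step} give
$$
\E_g\|\phi_h(e_ig)-\phi_h(g)\|^2\leq 4(i-1)\epsilon.
$$
Expanding $\phi_h$ in the characters of the cube, we obtain the Poincar\'{e}
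inequality
\begin{equation}\label{var}
n-\|\E_g\phi_h(g)\|^2\leq\frac14\sum_{i=1}^p\E_g\|\phi_h(e_ig)-\phi_h(g)\|^2
\leq\frac{p(p-1)}{2}\,\epsilon.
\end{equation}

Lastly, let $H$ be the space of functions $\psi:G\rightarrow\R^n$ with
$\psi(-g)=-\psi(g)$, equipped with the inner product
$\E_g\la\psi(g),\psi'(g)\ra$. The orthogonal operators
$(U_h\psi)(g):=\psi(gh)$ make $H$ a $C_p$-module. The map
$W:\R^n\rightarrow H$, $(Wz)(g):=f(g)z$, is an isometric embedding, and
$W^{t}U_hW=\E_g\phi_h(g)$. Consider
$$
\Theta:=\E_h\,U_hWW^{t}U_h^{-1}.
$$
It is symmetric, it commutes with all $U_h$, and its eigenvalues $\theta$ lie in
$[0,1]$. Moreover,
$$
{\rm tr}\,\Theta=n,\qquad{\rm tr}\,\Theta^2=\E_h\|W^{t}U_hW\|^2.
$$
So $\sum\theta(1-\theta)\leq p(p-1)\epsilon/2$ by~\eqref{var}. The sum of the
eigenspaces with $\theta>1/2$ is a $C_p$-module, whose dimension $m$ is
therefore a multiple of $\delta(p+1)$. We conclude that
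$$
|n-m|\leq\sum\min\{\theta,1-\theta\}\leq 2\sum\theta(1-\theta)
\leq p(p-1)\epsilon.
$$
\end{proof}

The point of the following corollary is that Lemma~\ref{stable} is applied to as
few of the $J_i$ as possible.

\begin{corollary}\label{boot} Suppose $d\geq 1$ and $\delta(j_0)$ divides $n$
for some $j_0>\lambda(d)$. Then $\delta(r)$ divides $n$.
\end{corollary}

\begin{proof} Suppose not. Let $j$ be the largest integer such that $\delta(j)$
divides $n$. Then $j_0\leq j<r$, and $n$ is even. By~\eqref{delta},
$\delta(j+1)=2\delta(j)$ and $n$ is an odd multiple of $\delta(j)$. So every
multiple of $\delta(j+1)$ is at distance at least $\delta(j)$ from $n$. Applying
Lemma~\ref{stable} to $J_1,\cdots,J_j$ of Lemma~\ref{complete}, we find
$$
\delta(j)\leq 8j(j-1)d.
$$
That is, $j\leq\lambda(d)$, which contradicts $j\geq j_0$.
\end{proof}

\section{Classification of the types}

\subsection{The Hurwitz--Radon range}

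\begin{theorem}\label{main} Let $d\geq 1$ and $r>d+\lambda(d)$. An orthogonal
multiplication of type $[r,s,s+d]$ exists if and only if the type is classical.
A full one exists if and only if $\delta(r)$ divides $s+d$.
\end{theorem}

\begin{proof} First let $F$ be full, and put $n=s+d$. By~\eqref{k} we have
$k\geq r-d>\lambda(d)$. If $n>N$, then Corollary~\ref{thin} gives
$\delta(k)\leq r-k\leq d$, so that $k\leq\lambda(d)$, which is absurd. Hence
$n=N$, and $\delta(k)$ divides $n$ by Proposition~\ref{shape}.
Corollary~\ref{boot} with $j_0=k$ now shows that $\delta(r)$ divides $n$.

For an arbitrary $F$, the span of the image has dimension $s+d'$ with
$0\leq d'\leq d$. This dimension is a multiple of $\delta(r)$, by the
Hurwitz--Radon theorem if $d'=0$, and by what we have just proved if $d'\geq 1$,
since $r>d'+\lambda(d')$. So the type is classical. We have already noted that
every classical type occurs.

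Lastly, suppose $\delta(r)$ divides $s+d$. Restrict a multiplication of type
$[r,s+d,s+d]$ to an $s$-dimensional subspace of its second factor. The dimension
of the span of the image is a multiple of $\delta(r)$ between $s$ and $s+d$.
Since $d<r\leq\delta(r)$, it is $s+d$.
\end{proof}

Theorem~\ref{main} says that $t(d)\leq d+\lambda(d)$. Together with
Example~\ref{ex1}, this proves~\eqref{limit}.

\begin{corollary} Let $\overline{s}$ be the least multiple of $\delta(r)$ with
$\overline{s}\geq s$. If $\overline{s}\leq r+s-\lambda(r)$, then
$r*s=\overline{s}$. Otherwise, $r*s\geq r+s-\lambda(r)$.
\end{corollary}

\begin{proof} We always have $r*s\leq\overline{s}$. Put $d:=r*s-s$, and suppose
$d<r-\lambda(r)$. Then either $d=0$ or $r>d+\lambda(d)$. In both cases the type
$[r,s,s+d]$ is classical, so that $r*s=\overline{s}$.
\end{proof}

\subsection{The first gap}

\begin{theorem}\label{gap} Let $2\leq r\leq s$, and let $F$ be a full orthogonal
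multiplication of type $[r,s,n]$ with $n\leq r+s-\kappa(r)$. Then $F$ is
surjective and $n=r\circ s$.
\end{theorem}

\begin{proof} If $n>N$, then $k\leq\kappa(r)$ by Corollary~\ref{thin}. This gives
$n>r+s-\kappa(r)$, contrary to our assumption. So $n=N$, and
Proposition~\ref{onto} applies.
\end{proof}

\begin{remark} In particular, either $r*s=r\circ s$ or $r*s>r+s-\kappa(r)$. When
$\delta(r)$ divides $s$, the smallest range dimension is $s$. By
Theorem~\ref{gap} and Example~\ref{ex2}, the next one lies between
$r+s-\kappa(r)+1$ and $r+s$.
\end{remark}

\subsection{The case when $r\leq 11$}
We have $\kappa(r)\leq 3$ for $r\leq 7$, and $\kappa(r)=4$ for
$8\leq r\leq 12$. We now gain one more dimension for $8\leq r\leq 11$.

\begin{theorem}\label{small} Let $2\leq r\leq s$ and $r\leq 11$, and let $F$ be a
full orthogonal multiplication of type $[r,s,n]$ with $n\leq r+s-3$. Then $F$ is
surjective and $n=r\circ s$.
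\end{theorem}

By Proposition~\ref{onto} it suffices to exclude $n>N$. So assume $n>N$ until the
end of the proof. Then $k\geq 4$, while $k+\delta(k)\leq 11$ by
Corollary~\ref{thin}. Hence
$$
k=4,\qquad n=N+1,
$$
and $\Sigma$ is a hypersurface. If $\xi\neq 0$ is normal at a regular point, then
the rank of $M_\xi$ is a nonzero multiple of $4$ not exceeding $r-4\leq 7$. So by
Proposition~\ref{shape},
\begin{equation}\label{four}
{\rm rank}\,M_\xi=4,
\end{equation}
and $b_\xi$ has exactly one positive and one negative eigenvalue, each of
multiplicity $4$. We derive a contradiction through three lemmas.

\begin{lemma}\label{quadric} There is a symmetric operator $A$ on $Z$, with five
positive and five negative eigenvalues, such that $\la A(xy),xy\ra=0$ for all $x$
and $y$. At every regular $u$, the vector $Au$ is a nonzero normal vector.
\end{lemma}

\begin{proof} The operator $Q_w:=|w|^2Id-M_w^{t}M_w$ on $X$ is positive
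semidefinite and quadratic in $w$. Every $w$ near a regular $u$ can be written as
$w=u'+\tau\xi'$, where $u'\in\Sigma$ and $\xi'$ is a unit normal at $u'$. By the
second statement of Proposition~\ref{shape} applied to $u'/|u'|$, the largest
singular value of $M_w$ is $|u'|$, with multiplicity $4$. So the smallest
eigenvalue of $Q_w$ is $\tau^2$, with multiplicity $4$.

Factor $\det(z\,Id-Q_w)$ into irreducible polynomials in $\R[z,w]$, each monic in
$z$. They are homogeneous when $z$ is given degree $2$. Let $P(z,w)$ be the
product of the distinct factors whose exponent is at least $4$. Since
$r\leq 11$, the degree $e$ of $P$ in $z$ is at most $2$. For generic $w$, the
distinct factors have simple roots and no common root. Hence $P(\tau^2,w)=0$ for
generic $w$ near $u$, and by continuity for all $w$ near $u$.

The form $(-1)^eP(0,w)$ is a product of $e$ eigenvalues of $Q_w$. It is therefore
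nonnegative, and it is positive near $u$ when $\tau\neq 0$. It has degree at most
$4$, and it vanishes on $\Sigma$. Being nonnegative, it vanishes there together
with its gradient. Write it as $E^2E_1$, where $E_1$ has no repeated factor. The
common zeros of $E_1$ and $\nabla E_1$ form a set of dimension at most $n-2$. It
follows that $E$ vanishes on the hypersurface $\Sigma$.

Thus the polynomial $E(xy)$ vanishes on an open set, and so identically. As $F$
is full, $E$ cannot be linear. Hence $E(w)=\la Aw,w\ra$ for a nonzero symmetric
$A$. Substituting~\eqref{curve} into $E=0$, we find at every regular $u$ that
$Au\perp T$ and
\begin{equation}\label{AB}
\la AL_xm,L_xm\ra=-b_{Au}(m)
\end{equation}
for every unit $x\in X_u$ and every $m\in V_u$.

The regular vectors span $Z$, so that $Au\neq 0$ for at least one of them. There
$T=(Au)^\perp$ is the $A$-orthogonal complement of the isotropic vector $u$, and
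by~\eqref{AB} the form $E$ has signature $(4,4)$ on it. So $A$ has signature
$(5,5)$. In particular, $E$ vanishes on no hyperplane, and~\eqref{AB} shows that
$Au\neq 0$ for every regular $u$.
\end{proof}

Accordingly, we write
$$
\la Aw,w\ra=|\pi_+w|^2-|\pi_-w|^2,
$$
where $(\pi_+,\pi_-):Z\rightarrow\R^5\oplus\R^5$ is surjective with kernel
$\ker A$.

Fix a regular $u$ and a unit normal $\xi$ at $u$. Let $1/\tau$ be the positive
eigenvalue of $b_\xi$, and set $w:=u+\tau\xi$. Then $M_w$ agrees with $M_u$ on
$X_u$, and it maps $X_u^\perp$ into $Y_u^\perp$. On $V_u$, the form
$$
\|(p,q)\|^2-\tau b_\xi(p,q)=|q-M_wp|^2+|p|^2-|M_wp|^2
$$
is positive semidefinite with a $4$-dimensional kernel. Hence $M_w$ has norm $1$,
and the subspace $X'$ on which it preserves lengths has dimension $8$ and
contains $X_u$. On the unit sphere $S^7$ of $X'$ define
$$
h(x):=x\,(M_wx),\qquad \eta_\pm(x):=\frac{\pi_\pm h(x)}{|\pi_\pm h(x)|}\in S^4.
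$$

\begin{lemma}\label{hopf} Every $h(x)$ is regular, so that $\eta_\pm$ are well
defined. The map $\eta_+:S^7\rightarrow S^4$ has Hopf invariant $\pm 1$, whereas
$\eta_-$ is null-homotopic.
\end{lemma}

\begin{proof} We have $\la w,h(x)\ra=1$. So if unit vectors $x',y'$ satisfy
$x'y'=h(x)$, then $\la M_wx',y'\ra=1$, which forces $x'\in X'$ and $y'=M_wx'$.
Therefore $X_{h(x)}\subset X'$, and the fibers of $h$ are the unit spheres of the
spaces $X_{h(x)}$. One of these spaces is $X_u$. Each of the others has dimension
at least $4$ and meets $X_u$ trivially in $X'\simeq\R^8$. Hence all have
dimension $4$, and $h(x)$ is regular. By Lemma~\ref{quadric}, $Ah(x)\neq 0$, so
that
$$
\ell(x):=|\pi_+h(x)|=|\pi_-h(x)|>0.
$$

Put $y:=M_wx$, so that $M_w^{t}y=x$. If $v$ is tangent to $S^7$ at $x$, then
$dh(v)=v\,y+x\,(M_wv)$. When this vanishes, $|v\,y|=|x\,(M_wv)|=|v|$
and~\eqref{polar} give $\la M_{h(x)}v,M_wv\ra=|v|^2$, so that $v\in X_{h(x)}$.
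Thus the kernel of $dh$ is the tangent space to the fiber.

For all $p\in X$ and $q\in Y$ we have
$$
\la w,py+xq\ra=\la p,x\ra+\la y,q\ra=\la h(x),py+xq\ra.
$$
So $w-h(x)$ is a normal vector at $h(x)$, of length $\tau$. Hence
$Ah=c\,(w-h)$ for a smooth function $c$ without zeros. Changing $A$ to $-A$ if
necessary, which interchanges $\pi_+$ and $\pi_-$, we assume $c<0$.
Differentiating, and pairing with $dh(v)\perp w-h$, we obtain
$$
\ell^2\big(|d\eta_+(v)|^2-|d\eta_-(v)|^2\big)=\la A\,dh(v),dh(v)\ra
=-c\,|dh(v)|^2.
$$
This is positive unless $v$ is tangent to a fiber of $h$.

It follows that $\eta_+$ is a submersion, and hence a fiber bundle. Its fibers
are connected since $S^4$ is simply connected, so that they are the great
$3$-spheres on which $h$ is constant. Any two of these link once, and so the Hopf
invariant of $\eta_+$ is $\pm 1$. Moreover, $\eta_-=\sigma\circ\eta_+$ for a
smooth map $\sigma:S^4\rightarrow S^4$ that strictly shortens every nonzero
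tangent vector. Such a map has degree $0$.
\end{proof}

\begin{lemma}\label{lift} There is a continuous map $g:S^7\rightarrow O(5)$ such
that $\eta_+(x)=g(x)\eta_-(x)$.
\end{lemma}

\begin{proof} Let $x\in S^7$, $y:=M_wx$ and $u':=h(x)$. For
$p\in X_{u'}^\perp$ and $q\in Y$,~\eqref{AB} at the regular vector $u'$ gives
$$
\la A(xq),py\ra=-\la M_{Au'}p,q\ra.
$$
By~\eqref{four}, the functionals $\la A\,\cdot\,,py\ra$ restricted to $xY$ span a
space of dimension $4$. They all vanish at $u'\in xY$, and yet $Au'\neq 0$. Hence
the image of $xY$ under $(\pi_+,\pi_-)$ has dimension at least $5$. Since
$|\pi_+|=|\pi_-|$ on $xY$, this image is the graph $\{(g(x)z,z):z\in\R^5\}$ of an
orthogonal transformation $g(x)$. It varies continuously because its dimension is
constant. The lemma follows from $h(x)\in xY$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{small}}] By Lemmas~\ref{hopf}
and~\ref{lift}, $\eta_+$ is homotopic to $x\mapsto g(x)z_0$ for a fixed
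$z_0\in S^4$. Multiplying $g$ on the right by a reflection that fixes $z_0$, we
may assume $g$ takes values in $SO(5)$. Then $g$ lifts to $Spin(5)=Sp(2)$. The
orbit map $Sp(2)\rightarrow S^4$ factors as
$$
Sp(2)\rightarrow Sp(2)/Sp(1)=S^7\rightarrow S^4,
$$
where the second arrow is the Hopf fibration. As $\eta_+$ has Hopf invariant
$\pm 1$, the composite $S^7\rightarrow Sp(2)\rightarrow S^7$ has degree $\pm 1$.
By the homotopy sequence of $Sp(1)\rightarrow Sp(2)\rightarrow S^7$, the group
$\pi_6(S^3)\simeq{\mathbb Z}_{12}$ then injects into $\pi_6(Sp(2))$. But the
latter group is in the stable range, and it vanishes by Bott
periodicity~\cite{H}. This is a contradiction.
\end{proof}

\begin{corollary} Up to orthogonal changes of coordinates, an orthogonal
multiplication of type $[8,8,n]$ with $n\leq 13$ is the octonion multiplication
followed by an isometric embedding of $\R^8$ in $\R^n$.
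\end{corollary}

\begin{proof} By Theorem~\ref{small} its image spans a space of dimension
$8\circ 8=8$. Now apply Hurwitz's classification of the normed algebras.
\end{proof}

\begin{remark} By Example~\ref{ex3}, neither $r+s-3$ in Theorem~\ref{small} nor
$13$ in the corollary can be increased. We do not know whether
Theorem~\ref{small} holds for $r\geq 12$.

Theorem~\ref{main} determines the types and the range dimensions, but not the
multiplications themselves. We have not decided whether, when $r>d+\lambda(d)$,
every full multiplication is the restriction of a square one with the same range,
nor whether the term $O(\log\log d)$ in the bound for $t(d)$ is necessary.
\end{remark}

\begin{thebibliography}{99}

\bibitem{A} J. Adem, {\em On the Hurwitz problem over an arbitrary field, I and
II}, Bol. Soc. Mat. Mexicana {\bf 25} (1980), 29--51, and {\bf 26} (1981), 29--41.

\bibitem{BF} M. A. Berger and S. Friedland, {\em The generalized Radon--Hurwitz
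numbers}, Compositio Math. {\bf 59} (1986), 113--146.

\bibitem{CW} Q.-S. Chi and H. Wang, {\em Orthogonal multiplications of type
$[3,4,p]$, $p\leq 12$}, arXiv:1705.04762.

\bibitem{DI} D. Dugger and D. C. Isaksen, {\em Algebraic $K$-theory and
sums-of-squares formulas}, Doc. Math. {\bf 10} (2005), 357--366.

\bibitem{F} D. Ferus, {\em Totally geodesic foliations}, Math. Ann. {\bf 188}
(1970), 313--316.

\bibitem{G} J. Gao, {\em Quantum union bounds for sequential projective
measurements}, Phys. Rev. A {\bf 92} (2015), 052331.

\bibitem{GT} H. Gauchman and G. Toth, {\em Real orthogonal multiplications of
codimension two}, Nova J. Algebra Geom. {\bf 3} (1994), 41--72.

\bibitem{GH} W. T. Gowers and O. Hatami, {\em Inverse and stability theorems for
approximate representations of finite groups}, Sb. Math. {\bf 208} (2017),
1784--1817.

\bibitem{H} D. Husemoller, {\em Fibre Bundles}, 3rd ed., Springer, 1994.

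\bibitem{L} K. Y. Lam, {\em Some new results on composition of quadratic forms},
Invent. Math. {\bf 79} (1985), 467--474.

\bibitem{LY1} K. Y. Lam and P. Yiu, {\em Sums of squares formulae near the
Hurwitz--Radon range}, Contemp. Math. {\bf 58}, Part II (1987), 51--56.

\bibitem{LY2} K. Y. Lam and P. Yiu, {\em Geometry of normed bilinear maps and the
16-square problem}, Math. Ann. {\bf 284} (1989), 437--447.

\bibitem{La} J. M. Landsberg, {\em On degenerate secant and tangential varieties
and local differential geometry}, Duke Math. J. {\bf 85} (1996), 605--634.

\bibitem{P} M. Parker, {\em Orthogonal multiplications in small dimensions},
Bull. London Math. Soc. {\bf 15} (1983), 368--372.

\bibitem{Sh} D. B. Shapiro, {\em Compositions of Quadratic Forms}, de Gruyter,
2000.

\bibitem{Sl} W. Slofstra, {\em Lower bounds on the entanglement needed to play
XOR non-local games}, J. Math. Phys. {\bf 52} (2011), 102202.

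\bibitem{T} G. Toth, {\em On the space of orthogonal multiplications in three and
four dimensions and Cayley's nodal cubic}, Beitr. Algebra Geom. {\bf 57} (2016),
407--439.

\bibitem{Y} P. Yiu, {\em Quadratic forms between spheres and the non-existence of
sums of squares formulae}, Math. Proc. Cambridge Philos. Soc. {\bf 100} (1986),
493--504.

\bibitem{ZZ} C. Zhang and H. Zhu, {\em The Hurwitz sum-of-squares problem depends
on the base field}, arXiv:2605.00590.

\bibitem{Z} J. Zhu, {\em On a conjecture of D. B. Shapiro}, arXiv:2606.10391.

\end{thebibliography}

\end{document}
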